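\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qp}{\Q_p}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Qpbar}{\Qbar_p}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Lc}{\mathcal{L}}
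\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\fin}{\mathrm{f}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\rel}{\mathrm{rel}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title{\textbf{Modular abelian varieties of rank zero and Bloch--Kato groups in \(p\)-adic families}}
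\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that asymptotically at least half of the Hilbert newforms of weight two and level \(\nf\pf^n\) over a totally real field have a finite Mordell--Weil group, where \(\pf\) is a prime of degree one and \(n\) tends to infinity.
This is the proportion predicted by the minimalist conjecture, and we deduce the whole conjecture for these families from the finiteness of Tate--Shafarevich groups.
We obtain similar results for twists by a class of Artin representations of arbitrary dimension.
The proof combines the variation of Bloch--Kato groups over a Hecke algebra with \(p\)-adic transcendence.
\end{abstract}

\noindent{\small\textbf{Mathematics Subject Classification (2020):} Primary: \texttt{11G40}. Secondary: \texttt{11F41}, \texttt{11F80}, \texttt{11J81}.}

\tableofcontents

\section{Introduction}

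It is expected that half of all modular abelian varieties have rank zero, and that the other half have rank one over their Hecke field.
We prove the lower bound of one half for rank zero when the level grows through the powers of a prime of degree one, over an arbitrary totally real field.

\subsection{Motivation}

Let \(F\) be a totally real number field.
By a \emph{newform} we mean a normalised cuspidal Hilbert newform over \(F\), of parallel weight two and trivial central character, with coefficients in \(\Qbar\).
A newform \(f\) has a totally real Hecke field \(\Q_f \subset \Qbar\) and a root number \(\varepsilon(f) \in \{\pm 1\}\).
If \(f\) occurs on a Shimura curve, then it cuts out an abelian variety \(A_f\) over \(F\) of dimension \([\Q_f:\Q]\), on which \(\Q_f\) acts up to isogeny~\cite[Chapter~3]{YZZ}.
Set
\[
 r(f) = \dim_{\Q_f} A_f(F) \otimes \Q .
\]

The \emph{minimalist conjecture} predicts that, as the level grows, almost all newforms satisfy \(r(f)=0\) if \(\varepsilon(f)=1\), and \(r(f)=1\) if \(\varepsilon(f)=-1\).
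For \(F=\Q\), it goes back to Brumer's conjecture~\cite{Brumer} that the rank of \(J_0(N)(\Q)\) is asymptotic to half the dimension of \(J_0(N)\).

The usual approach is analytic.
By the work of Kolyvagin and Logachev~\cite{KL} and of Zhang~\cite{Zhang}, the non-vanishing of the central \(L\)-value of \(f\) implies \(r(f)=0\).
Mollified moments give a positive proportion of non-vanishing: see Kowalski and Michel~\cite{KM}, VanderKam~\cite{VanderKam}, and Iwaniec and Sarnak~\cite{IS} for prime or squarefree levels, Rouymi~\cite{Rouymi} and Balkanova and Frolenkov~\cite{BF} for prime power levels, and Trotabas~\cite{Trotabas} for Hilbert newforms.
The proportions obtained in these articles do not exceed one quarter of all newforms, which is half of the prediction.

The same question can be asked about the points of \(A_f\) over a fixed finite extension of \(F\), that is, about the twists of \(A_f\) by a fixed Artin representation.
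Euler systems are available for certain representations of small dimension, for instance in~\cite{BDR,DR}.
For a general Artin representation, even the analytic continuation of the twisted \(L\)-function is unknown.

\subsection{Main results}
\label{subsec:results}

We fix a non-zero ideal \(\nf\) of \(\Oc_F\) and a prime \(\pf\) of \(F\) above a prime number \(p\), subject to the following hypotheses.
\begin{itemize}
 \item The prime \(p\) is odd, unramified in \(F\), and prime to \(\nf\), and \(F_\pf = \Qp\).
 \item If \([F:\Q]\) is even, then some prime \(\qf\) divides \(\nf\) exactly once.
\end{itemize}
The first hypothesis holds for a set of primes \(\pf\) of density one.
The second ensures that our newforms occur on a Shimura curve.
Let \(\Xc_n\) be the set of newforms of conductor \(\nf\pf^n\), and let \(\Xc = \bigcup_{n \geq 0} \Xc_n\).
A property holds for \emph{almost all} \(f \in \Xc\) if the proportion of \(f \in \Xc_n\) satisfying it tends to \(1\).

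\begin{theorem} \label{thm:A}
 We have
 \[
  \liminf_{n \to \infty} \frac{\#\{ f \in \Xc_n : A_f(F) \text{ is finite}\}}{\#\Xc_n} \geq \frac12 .
 \]
\end{theorem}

This is a special case of a statement about Artin twists.
Let \(\tau\) be an irreducible Artin representation of \(\Gal(\Qbar/F)\) over \(\Qbar\), and let \(L/F\) be the extension which it cuts out.
We assume the following condition.
\begin{itemize}
 \item[(R)] The representation \(\tau\) is unramified at the primes above \(p\), and there is a sign \(\lambda \in \{\pm1\}\) such that \(\tau(\Frob_\pf)\) has the eigenvalue \(\lambda\) with multiplicity one, and all its other eigenvalues equal \(-\lambda\).
\end{itemize}
Let \(r(f,\tau)\) be the multiplicity of \(\tau\) in \((A_f(L) \otimes \Q) \otimes_{\Q_f} \Qbar\), and set
\[
 \delta_n(\tau) = \frac{\#\{ f \in \Xc_n : r(f,\tau) = 0\}}{\#\Xc_n}.
\]

\begin{theorem} \label{thm:B}
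 If \(\tau\) satisfies \textup{(R)}, then
 \[
  \liminf_{n \to \infty} \frac{\delta_n(\tau) + \delta_{n+1}(\tau)}{2} \geq \frac12 .
 \]
 If moreover \(\tau\) has dimension one, then \(\liminf_{n \to \infty} \delta_n(\tau) \geq \frac12\).
\end{theorem}

Theorems~\ref{thm:A} and~\ref{thm:B} are unconditional.
The rest of the minimalist conjecture follows from the finiteness of Tate--Shafarevich groups.
Under that hypothesis, the constant \(\frac12\) is optimal for self-dual \(\tau\).

\begin{theorem} \label{thm:C}
 Assume that \(\tau\) satisfies \textup{(R)}, and that \(\Sha(A_f/L)[p^\infty]\) is finite for almost all \(f \in \Xc\).
 \begin{enumerate}
  \item We have \(r(f,\tau) \leq 1\) for almost all \(f \in \Xc\).
  \item If \(\tau\) is self-dual, then \(\frac12(\delta_n(\tau)+\delta_{n+1}(\tau))\) tends to \(\frac12\).
  \item If \(\tau\) is trivial, then \(r(f) = \frac12(1-\varepsilon(f))\) for almost all \(f \in \Xc\).
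 \end{enumerate}
\end{theorem}

Let \(J_n\) be the Jacobian of the Shimura curve of level \(\nf\pf^n\) defined in \S\ref{subsec:hecke}.
If \(F=\Q\) and \(\nf=(N)\), then \(J_n = J_0(Np^n)\).

\begin{corollary} \label{cor:D}
 As \(n\) tends to infinity, the following hold.
 \begin{enumerate}
  \item The Jacobian \(J_n\) has a quotient of dimension at least \((\frac12 - o(1)) \dim J_n\) whose Mordell--Weil group over \(F\) is finite.
  \item If \(\Sha(J_n/F)[p^\infty]\) is finite for every \(n\), then \(\rank J_n(F) = (\frac12+o(1)) \dim J_n\).
 \end{enumerate}
\end{corollary}

\begin{examples}
 In each of the following cases, condition (R) holds for a set of primes \(\pf\) of positive density.
 \begin{enumerate}
  \item Let \(F'/F\) be an extension of degree \(m \geq 2\) whose Galois closure has group \(S_m\), and let \(\tau\) be the standard representation of dimension \(m-1\).
  Condition (R) holds if \(p\) is unramified in \(F'\) and \(\Frob_\pf\) is a transposition.
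  The equality \(r(f,\tau)=0\) then means that \(A_f(F')\) and \(A_f(F)\) have the same rank.
  \item Let \(\tau\) be irreducible of dimension two or three, with a non-scalar involution in its image.
  This includes the irreducible representations induced from ring class characters of an arbitrary quadratic extension of \(F\), and the three-dimensional irreducible representations of \(A_5\) and \(\mathrm{PSL}_2(\mathbf{F}_7)\).
  \item Let \(\tau\) be a character of finite order.
 \end{enumerate}
\end{examples}

\begin{remark}
 We do not prove the whole minimalist conjecture unconditionally.
 The proof of Theorem~\ref{thm:A} bounds Mordell--Weil groups without showing that the corresponding Selmer groups vanish.
 It gives no non-vanishing of \(L\)-values, and it does not show that the newforms of rank zero which it produces have root number \(1\).
\end{remark}

\begin{remark}
 Several ingredients come from earlier work.
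 The comparison of Selmer groups defined by two isotropic local conditions is due to Mazur and Rubin~\cite{MR}; see also~\cite{PR,KMR}.
 Burungale, Kobayashi, Nakamura and Ota~\cite{BKNO} have decomposed the local cohomology of a generic symplectic family of rank two over \(\Qp\) into two lines, and have shown that a local sign decides which line is the Bloch--Kato group.
 We need a weak form of this phenomenon with no residual hypothesis, and we derive it from Nekov\'a\v{r}'s parity theorem~\cite{Nekovar}.
 The use of transcendence to show that \(p\)-adic logarithms of points do not vanish goes back to Brumer~\cite{Brumer67} and Bertrand~\cite{Bertrand}; see~\cite{BSW} for abelian varieties with many endomorphisms.
 Counting automorphic forms through Iwasawa modules follows Calegari and Emerton~\cite{CE} and Marshall~\cite{Marshall}.
\end{remark}

\subsection{Outline of the proof}

Suppose that \(\tau\) is trivial, and let \(V_f\) be the two-dimensional \(p\)-adic representation attached to \(A_f\).
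Since \(F_\pf=\Qp\), the space \(\HH^1(F_\pf,V_f)\) is a plane with a non-degenerate symmetric pairing, so it has exactly two isotropic lines.
The Bloch--Kato group is an isotropic line.
So is the image of the Selmer group with no condition at \(\pf\).
If these two lines are distinct, then every Selmer class is trivial at \(\pf\).
A point of infinite order has a non-zero \(p\)-adic logarithm, so \(A_f(F)\) is then finite, whatever the size of the Selmer group.

The newforms in \(\Xc\) are points of a Noetherian Hecke algebra.
Its spectrum has a finite stratification such that the dimension of the Selmer group with the zero condition at \(\pf\) is constant on each stratum.
By the parity theorem, on a given stratum the two lines are distinct for exactly one value of the root number.
We do not know which value this is.
However, we prove that the root numbers are equidistributed on every constructible subset of the spectrum, and Theorem~\ref{thm:A} follows.

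For general \(\tau\), the local representation at \(\pf\) is a sum of copies of \(V_f\) and of its unramified quadratic twist.
We fix the Bloch--Kato line of one of these two representations and let the other vary.
This changes the parity of \(n\), which explains the average in Theorem~\ref{thm:B}.

\subsection{Organisation of the article}

Section~\ref{sec:admissible} contains an estimate for Atkin--Lehner operators on admissible Banach representations.
In section~\ref{sec:families}, we deduce the equidistribution of root numbers, and we study Galois cohomology over the Hecke algebra.
Section~\ref{sec:log} provides the input from transcendence theory.
The main results are proved in section~\ref{sec:BK}.

\subsection{Notation}

We view \(F\) inside \(\Qbar\), and we fix an embedding \(\Qbar \to \Qpbar\) inducing the prime \(\pf\).
We fix \(\tau\) and \(\lambda\) as in (R).
Let \(E \subset \Qpbar\) be a finite extension of \(\Qp\) over which \(\tau\) is defined, and let \(\Oc\) be its ring of integers.

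Let \(\eta_{1}\) be the trivial character of \(\Gal(\Qbar/F)\).
We choose a quadratic character \(\eta_{-1}\), unramified at the primes dividing \(\nf p\), such that \(\eta_{-1}(\Frob_\pf)=-1\).
Let \(S\) be a finite set of places containing the archimedean places, the primes dividing \(\nf p\), and the primes at which \(\tau\) or \(\eta_{-1}\) ramifies.
Let \(\Gamma\) be the Galois group of the maximal extension of \(F\) unramified outside \(S\).
Galois cohomology is always continuous cohomology.

For a newform \(f\) occurring on a Shimura curve, we set \(V_f = V_p(A_f) \otimes_{\Q_f \otimes \Qp} \Qpbar\).
This representation is absolutely irreducible, its determinant is the cyclotomic character, and its Frobenius traces are the Hecke eigenvalues of \(f\).
If \(f\) has no complex multiplication (CM), then \(V_f\) remains absolutely irreducible on every open subgroup.

\section{Admissible representations of \texorpdfstring{\(\PGL_2(\Qp)\)}{PGL2(Qp)}}
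\label{sec:admissible}

Let \(G=\PGL_2(\Qp)\).
For a compact open subgroup \(H\) of \(G\), we set \(\Lambda(H) = \Oc[[H]][1/p]\).

\subsection{Torsion modules}

Let \(H\) be a uniform open pro-\(p\) subgroup of \(G\), with Lie lattice \(\hf\), and let \(H_j=\exp(p^j\hf)\).
The ring \(\Lambda(H)\) is a Noetherian domain.
Let \(C\) be the subgroup of diagonal elements of \(H\).

\begin{theorem}[Harris~\cite{Harris}] \label{thm:harris}
 If \(N\) is a finitely generated torsion \(\Lambda(H)\)-module, then its coinvariants satisfy \(\dim_E N_{H_j} = O(p^{2j})\).
\end{theorem}

Sharper forms of the next lemma are due to Marshall~\cite{Marshall} and Hu~\cite{Hu}.
The form which we need has a short proof.

\begin{lemma} \label{lem:torsion}
 If \(N\) is a finitely generated torsion \(\Lambda(H)\)-module, then \(\dim_E N_{CH_j} = o(p^{2j})\).
\end{lemma}
\begin{proof}
 Say that an irreducible smooth representation \(\sigma\) of \(H\) over \(\Qpbar\) has level \(i\) if \(i\) is the least integer such that \(H_i\) acts trivially.
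 Let \(\kappa_i\) be the maximum of \(\dim \sigma^C/\dim \sigma\) over the representations of level \(i\).
 We first show that \(\kappa_i\) tends to \(0\).

 Let \(i \geq 2\) and \(s=\lfloor i/2 \rfloor\).
 The group \(H_{i-s}/H_i\) is abelian, and is \(H\)-equivariantly isomorphic to \(\hf/p^s\hf\).
 By Clifford theory, the restriction of \(\sigma\) to this group is a multiple of the sum of the characters in one \(H\)-orbit.
 The orbit is represented by a linear form \(\xi \colon \hf \to \Zp\), which is surjective since \(\sigma\) has level \(i\).
 Fix a non-zero \(Y \in \hf\) with \(\exp(Y) \in C\).
 A vector fixed by \(C\) is fixed by \(\exp(p^{i-s}Y)\), hence
 \[
  \frac{\dim \sigma^C}{\dim \sigma} \leq \phi_s(\xi), \qquad \text{where } \phi_s(\xi) = \frac{\vol\{h \in H : \xi(\Ad(h)Y) \in p^s\Zp\}}{\vol(H)}.
 \]
 The adjoint representation is irreducible, so \(h \mapsto \xi(\Ad(h)Y)\) is a non-zero regular function on \(\PGL_2\), and its zero set in \(H\) has measure zero.
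 Thus the continuous functions \(\phi_s\) decrease pointwise to \(0\) on the compact set of surjective linear forms.
 By Dini's theorem the convergence is uniform, and \(\kappa_i\) tends to \(0\).

 The sum of the constituents of level \(i\) of \(N_{H_j} \otimes_E \Qpbar\) has dimension at most \(\dim_E N_{H_i}\).
 By Theorem~\ref{thm:harris}, we obtain
 \[
  \dim_E N_{CH_j} \leq \sum_{i \leq j} \kappa_i \dim_E N_{H_i} = O\Big(\sum_{i \leq j} \kappa_i p^{2i}\Big) = o(p^{2j}). \qedhere
 \]
\end{proof}

\subsection{Atkin--Lehner operators}

Let \(U_n\) be the image in \(G\) of the group of matrices in \(\GL_2(\Zp)\) which are upper triangular modulo \(p^n\).
It is normalised by the involution \(w_n = \left(\begin{smallmatrix} 0 & 1 \\ p^n & 0\end{smallmatrix}\right)\).
Recall that a unitary \(E\)-Banach representation of \(G\) is \emph{admissible} if its continuous dual is finitely generated over \(\Lambda(H)\) for one, and hence every, compact open subgroup \(H\).
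Closed subrepresentations of admissible representations are admissible~\cite{ST}.

\begin{proposition} \label{prop:AL}
 Let \(W\) be an admissible unitary Banach representation of \(G\).
 There is a real number \(c(W) \geq 0\) such that
 \[
  \dim_E W^{U_n} = c(W)p^n + o(p^n) \qquad \text{and} \qquad \tr(w_n \mid W^{U_n}) = o(p^n).
 \]
\end{proposition}
\begin{proof}
 We treat the two parities of \(n\) separately.
 Let \(n \geq 2\) and \(m=\lfloor n/2 \rfloor\).
 Conjugation by \(\mathrm{diag}(p^m,1)\) carries \(w_n\) to \(w_{n-2m}\), and carries \(U_n\) to the image \(U'_n\) of
 \[
  \begin{pmatrix} \Zp^\times & p^m\Zp \\ p^{n-m}\Zp & \Zp^\times \end{pmatrix}.
 \]
 The group \(\tilde U_n\) generated by \(U'_n\) and \(w_{n-2m}\) is contained in a compact open subgroup \(\Kc\) which depends only on the parity of \(n\): it is \(\PGL_2(\Zp)\) if \(n\) is even, and the normaliser of \(U_1\) if \(n\) is odd.
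 Choose a uniform open normal subgroup \(H\) of \(\Kc\).

 A finite normal subgroup of \(\Kc\) is centralised by an open subgroup of \(G\), and is therefore trivial.
 By a theorem of Ardakov and Brown~\cite[Theorem~A]{AB}, this implies that the Iwasawa algebra of \(\Kc\) over the residue field of \(\Oc\) is prime.
 Hence \(\Lambda=\Lambda(\Kc)\) is prime and Noetherian, and its classical ring of quotients \(Q\) is simple Artinian.
 Since \(\Lambda\) is a crossed product of \(\Lambda(H)\) with a finite group, \(Q\) is obtained by inverting the non-zero elements of \(\Lambda(H)\).

 Let \(M\) be the dual of \(W\).
 There are integers \(a \geq 1\) and \(b \geq 0\) such that \(Q \otimes_\Lambda M^a \simeq Q^b\).
 Clearing denominators gives \(\Lambda\)-linear maps \(\Lambda^b \to M^a\) and \(M^a \to \Lambda^b\) whose cokernels \(N\) and \(N'\) are torsion over \(\Lambda(H)\).
 Let \(\chi\) be one of the two characters of \(\tilde U_n/U'_n\).
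 The functor of \(\chi\)-coinvariants under \(\tilde U_n\) is right exact, so
 \[
  \big| a \dim_E W^{\tilde U_n = \chi} - b\,[\Kc : \tilde U_n] \big| \leq \dim_E N_{U'_n} + \dim_E N'_{U'_n}.
 \]
 The group \(U'_n\) contains \(CH_j\) for some \(j = n/2+O(1)\).
 By Lemma~\ref{lem:torsion}, the right-hand side is \(o(p^n)\).
 Since \(a \rank_{\Lambda(H)} M = b\,[\Kc:H]\), each of the two eigenspaces of \(w_n\) on \(W^{U_n}\) has dimension
 \[
  \frac{\vol(H) \rank_{\Lambda(H)} M}{2\vol(U_n)} + o(p^n).
 \]
 The numerator does not depend on \(H\), hence not on the parity of \(n\).
 Finally, \([U_0:U_n]=(p+1)p^{n-1}\).
\end{proof}

\section{Families of newforms}
\label{sec:families}

\subsection{Completed cohomology and the Hecke algebra}
\label{subsec:hecke}

Set \(\df=\Oc_F\) if \([F:\Q]\) is odd, and \(\df=\qf\) otherwise.
Let \(B\) be a quaternion algebra over \(F\) of discriminant \(\df\) which is split at exactly one real place.
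We identify \((B \otimes_F F_\pf)^\times/F_\pf^\times\) with \(G\).
Let \(\mf\) be an ideal with \(\df \mid \mf \mid \nf\), and let \(U\) be a compact open subgroup of \(G\).
We denote by \(X(\mf,U)\) the Shimura curve for the adjoint group \(B^\times/F^\times\) whose level is \(U\) at \(\pf\), and is given away from \(\pf\) by an Eichler order of level \(\mf/\df\).
The abelian variety \(J_n\) is the Jacobian of the smooth compactification of \(X(\nf,U_n)\).

We use the Betti cohomology of these curves, and we set
\[
 \tilde{\HH}^i(\mf) = \Big(\varprojlim_s \varinjlim_U \HH^i(X(\mf,U),\Oc/p^s)\Big)[1/p].
\]
By Emerton~\cite[\S 2.1]{Emerton}, these are admissible unitary Banach representations of \(G\), and for small \(U\) there is a spectral sequence
\[
 \HH^i(U,\tilde{\HH}^j(\mf)) \Rightarrow \HH^{i+j}(X(\mf,U),E).
\]
The set of connected components of the tower is a quotient of a ray class group of conductor \(\pf^\infty\) modulo squares, so \(\tilde{\HH}^0(\mf)\) is finite dimensional and smooth.
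The Lie algebra of \(G\) is semisimple, so \(\HH^i(U,\tilde{\HH}^0(\mf))=0\) for \(i \in \{1,2\}\), by the theorems of Lazard and Whitehead.
Therefore, for small \(U\) and then for every \(U\), we have
\begin{equation} \label{eq:control}
 \tilde{\HH}^1(\mf)^U = \HH^1(X(\mf,U),E).
\end{equation}

Let \(\TT_U\) be the \(\Oc\)-algebra generated by the Hecke operators \(T_v\), for \(v \notin S\), acting on the cuspidal part of \(\HH^1(X(\nf,U),E)\).
It is reduced, and finite and flat over \(\Oc\).
Set \(\TT=\varprojlim_U \TT_U\).
By the Chebotarev density theorem, there is a continuous two-dimensional pseudocharacter \(t \colon \Gamma \to \TT\) with \(t(\Frob_v)=T_v\), and its determinant is the cyclotomic character.

The ring \(\TT\) is a finite product of complete Noetherian local rings.
Indeed, fix a small pro-\(p\) subgroup \(H\), and let \(k\) be the residue field of \(\Oc\).
For \(U\) open and normal in \(H\), the module \(k[H/U]\) is a successive extension of trivial modules.
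Hence every maximal ideal of \(\TT\) occurs in the finite group \(\HH^1(X(\nf,H),k)\).
Each local factor of \(\TT\) is then a quotient of the universal deformation ring of a residual pseudocharacter of \(\Gamma\), and such a ring is Noetherian~\cite[\S 3]{Chenevier}.

By the Jacquet--Langlands correspondence, each \(f \in \Xc\) defines a morphism of \(\Oc\)-algebras \(x_f \colon \TT \to \Qpbar\).

\begin{definition}
 A subset of \(\Xc\) is \emph{constructible} if it is the inverse image of a constructible subset of \(\Spec \TT\) under the map \(f \mapsto \ker x_f\).
\end{definition}

\subsection{Equidistribution of root numbers}

\begin{proposition} \label{prop:equi}
 Let \(\Yc\) be a constructible subset of \(\Xc\).
 There is a real number \(d(\Yc)\) such that, for each \(s \in \{\pm1\}\),
 \[
  \lim_{n \to \infty} \frac{\#\{f \in \Yc \cap \Xc_n : \varepsilon(f)=s\}}{\#\Xc_n} = \frac{d(\Yc)}{2}.
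 \]
 Moreover, \(\#\Xc_n\) is asymptotic to a positive multiple of \(p^n\).
\end{proposition}
\begin{proof}
 By inclusion and exclusion, we may assume that \(\Yc\) is defined by the vanishing of an ideal \(I\) of \(\TT\).
 Let \(W(\mf)\) be the closure in \(\tilde{\HH}^1(\mf)\) of the space of cuspidal classes of finite level killed by \(I\).
 It is an admissible representation of \(G\).
 At each finite level, an element of \(\TT\) acts as an integral polynomial in the Hecke operators.
 Hence \(\TT\) acts by operators of norm at most \(1\) on the closure of the space of all cuspidal classes, and \(I\) kills \(W(\mf)\).

 By~\eqref{eq:control}, the space \(W(\mf)^{U_n}\) is therefore the direct sum of the space of cuspidal classes of level \(U_n\) killed by \(I\) and of a space of Eisenstein classes.
 The latter vanishes unless \(B=\mathrm{M}_2(\Q)\).
 In that case its dimension is at most the number of cusps, which is \(O(p^{n/2})\).

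 Let \(w\) be the product of the Atkin--Lehner involutions at the primes dividing \(\mf\).
 It preserves \(W(\mf)\) and commutes with \(G\).
 Proposition~\ref{prop:AL}, applied to the two eigenspaces of \(w\), gives a constant \(c_\mf\) such that
 \[
  \dim_E W(\mf)^{U_n} = c_\mf p^n + o(p^n), \qquad \tr(ww_n \mid W(\mf)^{U_n}) = o(p^n).
 \]
 Let \(\sigma_0\) be the divisor function on ideals, and let \(\square\) be the characteristic function of squares of ideals.
 By the theory of newvectors~\cite{Casselman}, a newform \(f\) whose conductor \(\cf_f\) satisfies \(\df \mid \cf_f \mid \mf\pf^n\) contributes
 \[
  2\sigma_0(\mf\pf^n/\cf_f) \qquad \text{and} \qquad \pm 2\varepsilon(f)\,\square(\mf\pf^n/\cf_f)
 \]
 to the dimension and to the trace if \(I\) kills \(f\), and contributes nothing otherwise.
 The sign \(\pm\) depends only on \(B\).
 The functions \(\sigma_0\) and \(\square\) have inverses for Dirichlet convolution which are supported on cubefree ideals.
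 Inverting, we obtain a constant \(c(I)\) such that
 \[
  \#(\Yc \cap \Xc_n) = c(I)p^n+o(p^n), \qquad \sum_{f \in \Yc \cap \Xc_n} \varepsilon(f) = o(p^n).
 \]

 It remains to check that \(c(0)>0\).
 For \(I=0\), the Gauss--Bonnet formula shows that the main term of the dimension is a positive constant times the index of the level.
 The convolution of this index with the inverse of \(\sigma_0\) is a product of local factors.
 At a prime of norm \(q\) and exponent \(e\), the factor is \(q-1\), \(q^2-q-1\) or \(q^{e-3}(q-1)^2(q+1)\), according as \(e=1\), \(e=2\) or \(e \geq 3\).
 All these factors are positive.
\end{proof}

\begin{lemma} \label{lem:CM}
 Almost all \(f \in \Xc\) have no CM.
\end{lemma}
\begin{proof}
 Only finitely many quadratic extensions of \(F\) are unramified outside \(S\), and each of them has finitely many CM types.
 Two Hecke characters of the same type which give rise to elements of \(\Xc_n\) differ by a ring class character of conductor dividing \(\nf\pf^{\lceil n/2 \rceil}\).
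 There are \(O(p^{n/2})\) such characters.
\end{proof}

\subsection{Specialisation of Galois cohomology}
\label{subsec:special}

In this subsection, \(P\) is a prime ideal of \(\TT\) contained in \(\ker x_f\) for at least one \(f \in \Xc\).
The ring \(R=\TT/P\) is a complete Noetherian local domain of characteristic zero.
Let \(K\) be its field of fractions.

We say that a property holds for \emph{general \(f\)} if there is a non-zero \(a \in R\) such that it holds for every \(f \in \Xc\) with \(x_f(P)=0\) and \(x_f(a) \neq 0\).
This set of newforms may be empty.
For a finitely generated \(R\)-module \(N\), we set \(N_K=N \otimes_R K\) and \(N_f=N \otimes_{R,x_f} \Qpbar\).
If \(D\) is a subspace of \(N_K\), then its \emph{specialisation} \(D_f \subseteq N_f\) is the span of the image of the inverse image of \(D\) in \(N\).
Given finitely many subspaces and linear or bilinear maps, generic freeness shows that, for general \(f\), specialisation preserves dimensions and ranks, and commutes with sums, intersections, images and inverse images.

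For a prime \(v\) above \(p\), a finite Galois module over \(F_v\) is \emph{flat} if it extends to a finite flat group scheme over the ring of integers \(\Oc_v\).
The class of flat modules is stable under finite sums, subquotients, and tensor products with unramified representations.

\begin{lemma} \label{lem:family}
 There is a finitely generated \(R\)-module \(T\), with a continuous linear action of \(\Gamma\) and an alternating equivariant pairing \(T \times T \to R(1)\), with the following properties.
 \begin{enumerate}
  \item For general \(f\), we have \(T_f \simeq V_f\), and the pairing on \(T_f\) is perfect.
  \item Every finite continuous quotient of \(T\) is flat at each prime \(v \neq \pf\) above \(p\).
 \end{enumerate}
\end{lemma}
\begin{proof}
 By Taylor's theorem~\cite{Taylor}, the image of \(t\) in \(R\) is the trace of a representation \(\rho \colon \Gamma \to \GL_2(\overline K)\).
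 Since \(t\) has an absolutely irreducible specialisation, there are \(g_1,\dots,g_4 \in \Gamma\) with \(\det(t(g_ig_j)) \neq 0\) in \(R\).
 The map \(y \mapsto (\tr(y\rho(g_i)))_i\) thus embeds the \(R\)-span \(\Rc\) of \(\rho(\Gamma)\) in \(R^4\).
 In particular, \(\Rc\) is finitely generated, the map \(\Gamma \to \Rc\) is continuous, and \(\Rc_K\) is a quaternion algebra.
 This algebra is split, since a complex conjugation is a non-scalar involution in it.

 Let \(T\) be the \(\Rc\)-submodule generated by a non-zero vector of the simple module \(K^2\).
 A suitable multiple of the determinant gives the pairing.
 For general \(f\), the representation \(T_f\) has dimension two and the same trace as \(V_f\).
 This proves (1).

 Let \(\Rc_\infty\) be the image of \(\TT[[\Gamma]]\) in \(\prod_g \End(V_g)\), where \(g\) runs over all the newforms occurring in \(\TT\).
 Under left multiplication, it is an inverse limit of Galois stable lattices in subrepresentations of finite sums of the representations \(V_p(A_g)\).
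 Each \(A_g\) has good reduction at \(v\), so every finite continuous quotient of \(\Rc_\infty\) is flat at \(v\).
 An element \(y\) of the kernel of \(\TT[[\Gamma]] \to \Rc_\infty\) satisfies \(t(y\gamma)=0\) for all \(\gamma \in \Gamma\), and so maps to zero in \(\Rc\).
 Hence \(\Rc\), and therefore \(T\), is a quotient of \(\Rc_\infty\).
\end{proof}

\begin{lemma} \label{lem:basechange}
 Let \(\Delta\) be \(\Gamma\) or the absolute Galois group of \(F_v\) for a finite place \(v\).
 Let \(N\) be a finitely generated \(R\)-module with a continuous linear action of \(\Delta\).
 Then \(\HH^i(\Delta,N)_f \simeq \HH^i(\Delta,N_f)\) for every \(i\) and for general \(f\).
\end{lemma}
\begin{proof}
 The \(R\)-modules \(\HH^i(\Delta,N)\) are finitely generated~\cite[\S 4.2]{SelmerComplexes}.
 Choose \(a \neq 0\) such that \(N[1/a]\) and the modules \(\HH^i(\Delta,N)[1/a]\), for \(i \leq 2\), are free over \(R[1/a]\).
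 The functors
 \[
  h^i(Q) = \HH^i(\Delta,N \otimes_R Q)[1/a]
 \]
 then form a \(\delta\)-functor on finitely generated \(R\)-modules.
 They vanish for \(i>2\), because \(p\) is odd.
 If \(h^{i+1}\) is exact, then \(h^i\) is right exact, so \(h^i(Q)=h^i(R) \otimes_R Q\), and \(h^i\) is exact by freeness.
 By descending induction, this formula holds for every \(i\).
 We take \(Q=x_f(R)\) and extend scalars to \(\Qpbar\).
\end{proof}

We write \(\HH^1_\fin\) for the finite Bloch--Kato group~\cite[\S 3]{BK}.

\begin{lemma} \label{lem:flat}
 Let \(v \neq \pf\) be a prime above \(p\).
 Let \(N\) be the tensor product of \(T\) with a stable \(\Oc\)-lattice in an Artin representation unramified at \(v\).
 There is a subspace of \(\HH^1(F_v,N)_K\) whose specialisation is \(\HH^1_\fin(F_v,N_f)\) for general \(f\).
\end{lemma}
\begin{proof}
 The ramification index of \(F_v\) is \(1<p-1\).
 By Raynaud~\cite[\S 3.3]{Raynaud}, a flat module \(N'\) therefore has a unique finite flat model \(\mathcal N'\), and the functor \(N' \mapsto \mathcal N'\) is exact.
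 The group \(\HH^1_{\mathrm{fppf}}(\Oc_v,\mathcal N')\) embeds in \(\HH^1(F_v,N')\), and \(\HH^2_{\mathrm{fppf}}(\Oc_v,\mathcal N')\) vanishes~\cite[III.1.1]{Milne}.
 We thus obtain a subfunctor \(\HH^1_\fl\) of \(\HH^1(F_v,-)\) on flat modules which preserves surjections.
 Its values are finite, so passing to inverse limits extends it to \(N\) and its quotients, and it still preserves surjections.

 Let \(N'\) be the maximal \(p\)-torsion-free quotient of \(N/(\ker x_f)N\).
 It is the Tate module of a \(p\)-divisible group \(\mathcal G\) over \(\Oc_v\), and \(\HH^1_\fl(N')\) classifies the extensions of \(\Qp/\Zp\) by \(\mathcal G\).
 The representations arising from \(p\)-divisible groups are exactly the crystalline representations with Hodge--Tate weights in \(\{0,1\}\)~\cite{Breuil}.
 Hence \(\HH^1_\fl(N')[1/p]=\HH^1_\fin(F_v,N'[1/p])\).
 Since \(\HH^1_\fl(N)\) maps onto \(\HH^1_\fl(N')\), the subspace \(\HH^1_\fl(N)_K\) has the required property.
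\end{proof}

\section{Logarithms of algebraic points}
\label{sec:log}

\subsection{The analytic subgroup theorem}

For an abelian variety \(A\) over \(\Qbar\), the fixed embedding defines a logarithm \(\log \colon A(\Qbar) \to \Lie(A) \otimes \Qpbar\), whose kernel is the torsion subgroup.
If \(\omega\) is an invariant differential, then we set \(\log_\omega = \omega \circ \log\).
We use the following \(p\)-adic form of W\"ustholz's theorem; see~\cite{Matev,FP}.

\begin{theorem}[Analytic subgroup theorem] \label{thm:AST}
 Let \(A\) be an abelian variety over \(\Qbar\), let \(V\) be a \(\Qbar\)-subspace of \(\Lie(A)\), and let \(x \in A(\Qbar)\).
 If \(\log x\) is a non-zero element of \(V \otimes \Qpbar\), then a non-zero multiple of \(x\) lies in an abelian subvariety whose Lie algebra is contained in \(V\).
\end{theorem}

\begin{corollary} \label{cor:periods}
 Let \(A\) be an abelian variety over \(L\), and let \(\Omega\) be the space of invariant differentials on \(A_{\Qbar}\).
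 The map
 \[
  \Omega \otimes_{\End_L(A) \otimes \Q} (A(L) \otimes \Q) \to \Qpbar, \qquad \omega \otimes x \mapsto \log_\omega x,
 \]
 is injective.
\end{corollary}
\begin{proof}
 Suppose that \(\sum_{i=1}^s \log_{\omega_i} x_i=0\).
 Consider the point \(x=(x_i)\) and the differential \(\omega=(\omega_i)\) on \(A^s\).
 After replacing \(x\) by a multiple, the Zariski closure of \(\Z x\) is an abelian subvariety \(A'\) defined over \(L\).
 Theorem~\ref{thm:AST}, applied to the kernel of \(\omega\), shows that \(\omega\) vanishes on \(\Lie(A')\).
 By Poincar\'e's reducibility theorem, there is an idempotent \(\pi \in \mathrm{M}_s(\End_L(A) \otimes \Q)\) with image \(A'\).
 Then \(\pi x=x\) and \(\pi^*\omega=0\), so
 \[
  \sum_i \omega_i \otimes x_i = \sum_i \omega_i \otimes (\pi x)_i = \sum_i (\pi^*\omega)_i \otimes x_i = 0. \qedhere
 \]
\end{proof}

\subsection{Modular abelian varieties}

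For \(f \in \Xc\), we set \(M_f=(A_f(L) \otimes \Q) \otimes_{\Q_f} \Qbar\).
Let \(\mathfrak P\) be the prime of \(L\) induced by the fixed embedding.

\begin{proposition} \label{prop:log}
 If \(f\) has no CM, then the local Kummer map \(M_f \to \HH^1(L_{\mathfrak P},V_f)\) is injective.
\end{proposition}
\begin{proof}
 Let \(D=\End_L(A_f) \otimes \Qbar\), which is a semisimple algebra.
 Let \(e \in \Q_f \otimes \Qbar \subseteq D\) be the idempotent attached to the inclusion \(\Q_f \subset \Qbar\).
 The algebra \(eDe \otimes_{\Qbar} \Qpbar\) embeds in the commutant of \(\Gal(\Qbar/L)\) acting on \(V_f\), which is \(\Qpbar\).
 Hence the right \(D\)-module \(eD\) is simple.

 Since \(\Q_f\) is totally real, the module \(\Omega\) of invariant differentials is free of rank one over \(\Q_f \otimes \Qbar\).
 Let \(\omega\) be a non-zero element of \(\Omega e\).
 The map \(eD \to \Omega\) sending \(e\) to \(\omega\) is then a split injection.
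 Since \(M_f = eD \otimes_D (A_f(L) \otimes \Qbar)\), Corollary~\ref{cor:periods} shows that \(\log_\omega \colon M_f \to \Qpbar\) is injective.

 Let \(Z=(\varprojlim_s A_f(L_{\mathfrak P})/p^s)[1/p] \otimes_{\Q_f \otimes \Qp} \Qpbar\).
 The map \(\log_\omega\) factors through \(Z\), so \(M_f \to Z\) is injective.
 Finally, the Kummer map embeds \(Z\) in \(\HH^1(L_{\mathfrak P},V_f)\).
\end{proof}

\section{Bloch--Kato groups in families}
\label{sec:BK}

\subsection{Selmer groups}

Let \(f \in \Xc\).
An abelian variety over a finite extension of \(\Q_\ell\) has a finite torsion subgroup.
Hence, at every finite place, the groups \(\HH^0\) of the Artin twists of \(V_f\) vanish, and by local duality so do the groups \(\HH^2\).
By the local Euler characteristic formula, the groups \(\HH^1\) also vanish at the places not above \(p\).

For \(\mu \in \{\pm1\}\), we set
\[
 \Pc_\mu(f) = \HH^1(F_\pf,V_f \otimes \eta_\mu), \qquad \Lc_\mu(f) = \HH^1_\fin(F_\pf,V_f \otimes \eta_\mu).
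\]
Since \(F_\pf=\Qp\), the space \(\Pc_\mu(f)\) has dimension two.
The Weil pairing is alternating, so local duality gives a non-degenerate symmetric pairing on \(\Pc_\mu(f)\).
This plane has exactly two isotropic lines.
The subspace \(\Lc_\mu(f)\) is its own orthogonal complement~\cite[Proposition~3.8]{BK}, so it is one of them.

By (R), there is a decomposition
\[
 \HH^1(F_\pf,V_f \otimes \tau) = \Pc_\lambda(f) \oplus \Pc_{-\lambda}(f)^{\dim \tau-1}.
\]
Let \(\Sel^\rel(f,\tau)\) be the space of classes in \(\HH^1(\Gamma,V_f \otimes \tau)\) whose localisation
\begin{itemize}
 \item lies in \(\HH^1_\fin(F_v,V_f \otimes \tau)\) at each prime \(v \neq \pf\) above \(p\), and
 \item lies in \(\Pc_\lambda(f) \oplus \Lc_{-\lambda}(f)^{\dim\tau-1}\) at \(\pf\).
\end{itemize}
Let \(\Sel^\str(f,\tau)\) and \(\Mc(f,\tau)\) be the kernel and the image of the projection
\[
 \Sel^\rel(f,\tau) \to \Pc_\lambda(f).
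\]
The inverse image of \(\Lc_\lambda(f)\) is the Bloch--Kato Selmer group \(\Sel(f,\tau)\) of \(V_f \otimes \tau\).
Thus
\begin{equation} \label{eq:dim}
 \dim \Sel(f,\tau) = \dim \Sel^\str(f,\tau) + \dim\big(\Mc(f,\tau) \cap \Lc_\lambda(f)\big).
\end{equation}
These definitions apply equally to the dual representation \(\tau^\vee\), with the same sign \(\lambda\), and to \(\eta_\mu\), with the sign \(\mu\).

The local conditions defining \(\Sel^\rel(f,\tau^\vee)\) are the orthogonal complements of those defining \(\Sel^\str(f,\tau)\).
Poitou--Tate duality~\cite[Theorem~1.7.3]{Rubin} therefore gives
\begin{equation} \label{eq:PT}
 \Mc(f,\tau^\vee) = \Mc(f,\tau)^\perp \quad \text{in } \Pc_\lambda(f).
\end{equation}
In particular, \(\Mc(f,\tau)\) is an isotropic line if \(\tau\) is self-dual.

The representation \(M_f\) of \(\Gal(L/F)\) is defined over a totally real field, so
\[
 r(f,\tau) = r(f,\tau^\vee) = \dim_{\Qbar}\,(M_f \otimes \tau)^{\Gal(L/F)}.
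\]
The Kummer map induces an injection
\begin{equation} \label{eq:kummer}
 (M_f \otimes \tau)^{\Gal(L/F)} \otimes_{\Qbar} \Qpbar \to \Sel(f,\tau),
\end{equation}
which is bijective if \(\Sha(A_f/L)[p^\infty]\) is finite; see~\cite[Example~3.11]{BK}.

\begin{proposition} \label{prop:criterion}
 If \(f\) has no CM and \(r(f,\tau)>0\), then \(\Mc(f,\tau)=\Lc_\lambda(f)\).
\end{proposition}
\begin{proof}
 Let \(x\) be a non-zero element of \((M_f \otimes \tau)^{\Gal(L/F)}\).
 Viewed as an equivariant map \(\tau^\vee \to M_f\), it is injective because \(\tau\) is irreducible.
 Let \(u \in \tau^\vee\) be the projection onto the \(\lambda\)-eigenline of the Frobenius element at \(\mathfrak P\).
 Then \(x(u) \neq 0\).

 Let \(c \in \Mc(f,\tau) \cap \Lc_\lambda(f)\) be the component in \(\Pc_\lambda(f)\) of the Kummer class of \(x\).
 Its restriction to \(L_{\mathfrak P}\) is the local Kummer class of \(x(u)\), which is non-zero by Proposition~\ref{prop:log}.
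 Hence \(\Lc_\lambda(f) \subseteq \Mc(f,\tau)\).
 The same argument gives \(\Lc_\lambda(f) \subseteq \Mc(f,\tau^\vee)\).
 By~\eqref{eq:PT}, the latter inclusion implies \(\Mc(f,\tau) \subseteq \Lc_\lambda(f)^\perp=\Lc_\lambda(f)\).
\end{proof}

\subsection{Variation over the Hecke algebra}

We use the following case of the parity conjecture~\cite{Nekovar}.

\begin{theorem}[Nekov\'a\v{r}] \label{thm:parity}
 Let \(g\) be a newform without CM.
 Assume that \([F:\Q]\) is odd, or that the local component of \(g\) at some finite place is a twist of the Steinberg representation.
 If \(h\) is the dimension of the Bloch--Kato Selmer group of \(V_g\) over \(F\), then \((-1)^h=\varepsilon(g)\).
\end{theorem}

For \(f \in \Xc\) and \(\mu \in \{\pm1\}\), we set \(s_\mu(f)=\varepsilon(f \otimes \eta_\mu)\).
If \(f\) has no CM, then Theorem~\ref{thm:parity} applies to \(f \otimes \eta_\mu\).
The conductor of \(\eta_{-1}\) is prime to \(\nf\pf\).
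By the formula for the root number of a twist, there is a sign \(c_0\), independent of \(f\) and \(n\), such that
\begin{equation} \label{eq:signs}
 s_1(f)=\varepsilon(f), \qquad s_{-1}(f)=c_0(-1)^n\varepsilon(f) \qquad \text{for } f \in \Xc_n.
\end{equation}

\begin{proposition} \label{prop:strata}
 There is a finite partition of \(\Xc\) into constructible subsets such that each part \(\Yc\) has the following properties.
 \begin{enumerate}
  \item The dimension of \(\HH^1(\Gamma,V_f \otimes \tau)\) is constant on \(\Yc\).
  \item For each \(s \in \{\pm1\}\), there are an integer \(\varrho(s) \geq 0\) and a set \(\Sigma(s) \subseteq \{\pm1\}\) with at most one element, such that every \(f \in \Yc\) without CM and with \(s_{-\lambda}(f)=s\) satisfies
  \[
   \dim \Sel^\str(f,\tau) = \varrho(s)
  \]
  and
  \[
   \Mc(f,\tau)=\Lc_\lambda(f) \iff s_\lambda(f) \in \Sigma(s).
  \]
  \item If \(\dim \tau=1\), then \(\Sigma(1)=\Sigma(-1)\).
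  If \(\tau\) is self-dual, then each \(\Sigma(s)\) has exactly one element.
 \end{enumerate}
\end{proposition}
\begin{proof}
 These properties pass to subsets of \(\Yc\), and \(\Spec\TT\) is compact for the constructible topology.
 It is therefore enough to find, for each prime ideal \(P\) of \(\TT\), an element \(a \notin P\) such that they hold for the set of \(f\) with \(x_f(P)=0\) and \(x_f(a) \neq 0\).
 We use the notation of \S\ref{subsec:special}.
 We shall replace \(a\) by a multiple finitely many times.
 If the set of newforms becomes empty at some stage, then there is nothing to prove, so we assume that this does not happen.

 Let \(T\) be the module of Lemma~\ref{lem:family}.
 Property (1) follows from Lemma~\ref{lem:basechange}.

 We next describe the Bloch--Kato lines at \(\pf\).
 Let \(\mu \in \{\pm1\}\), and set \(\Pc_\mu=\HH^1(F_\pf,T \otimes \eta_\mu)_K\).
 The cup product, with values in \(\HH^2(F_\pf,R(1))=R\), defines a symmetric pairing on \(\Pc_\mu\).
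 For general \(f\), the space \(\Pc_\mu\) specialises to \(\Pc_\mu(f)\), and the pairing specialises to a non-zero multiple of the local Tate pairing.
 Hence \(\Pc_\mu\) is a non-degenerate plane.

 The definition of \(\Sel^\rel(f,\eta_\mu)\) involves no condition at \(\pf\).
 By Lemmas~\ref{lem:basechange} and~\ref{lem:flat}, for general \(f\) this group is the specialisation of a fixed subspace of \(\HH^1(\Gamma,T \otimes \eta_\mu)_K\).
 Thus, for general \(f\), the dimension of \(\Sel^\str(f,\eta_\mu)\) is a constant \(b_\mu\), and \(\Mc(f,\eta_\mu)\) is the specialisation of a fixed subspace \(\Mc_\mu\) of \(\Pc_\mu\).
 By~\eqref{eq:PT}, the subspace \(\Mc_\mu\) is an isotropic line.
 Both isotropic lines of \(\Pc_\mu\) are therefore defined over \(K\).
 We label them \(\ell_\mu(1)\) and \(\ell_\mu(-1)\) in such a way that
 \[
  \Mc_\mu = \ell_\mu\big((-1)^{b_\mu+1}\big).
 \]
 For general \(f\), they specialise to the two isotropic lines of \(\Pc_\mu(f)\).

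 By~\eqref{eq:dim}, the dimension of \(\Sel(f,\eta_\mu)\) is \(b_\mu+1\) if \(\Lc_\mu(f)=\Mc(f,\eta_\mu)\), and is \(b_\mu\) otherwise.
 Theorem~\ref{thm:parity} now shows that, for general \(f\) without CM,
 \begin{equation} \label{eq:lines}
  \Lc_\mu(f) = \ell_\mu(s_\mu(f))_f .
 \end{equation}

 We return to \(\tau\).
 Let \(N\) be the tensor product of \(T\) with a stable lattice in \(\tau\), and let \(s \in \{\pm1\}\).
 Consider the subspace of \(\HH^1(\Gamma,N)_K\) cut out by the local conditions of Lemma~\ref{lem:flat} at the primes \(v \neq \pf\) above \(p\), and by the condition \(\Pc_\lambda \oplus \ell_{-\lambda}(s)^{\dim\tau-1}\) at \(\pf\).
 By~\eqref{eq:lines}, it specialises to \(\Sel^\rel(f,\tau)\) for general \(f\) without CM such that \(s_{-\lambda}(f)=s\).
 Let \(\varrho(s)\) be the dimension of the kernel of its projection to \(\Pc_\lambda\), and let \(\Mc(s)\) be the image.
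 Set
 \[
  \Sigma(s) = \{ s' \in \{\pm1\} : \Mc(s)=\ell_\lambda(s') \}.
 \]
 This set has at most one element.
 For general \(f\), an equality between two of our subspaces holds after specialisation if and only if it holds over \(K\).
 Together with~\eqref{eq:lines} for \(\mu=\lambda\), this proves (2).

 If \(\dim\tau=1\), then the construction does not involve \(s\).
 Suppose that \(\tau\) is self-dual.
 If \(\Mc(s)\) specialises to \(\Mc(f,\tau)\) for one of the newforms under consideration, then this specialisation is an isotropic line, so \(\Sigma(s)\) is non-empty.
 This is always the case if \(\dim \tau=1\).
 Otherwise, the assertion (2) is vacuous for this value of \(s\), and we may take \(\Sigma(s)=\{1\}\).
\end{proof}

\subsection{Ranks of Mordell--Weil groups}

We fix a partition as in Proposition~\ref{prop:strata}.
The densities \(d(\Yc)\) of its parts have sum \(1\).
Let \(\beta_n\) be the proportion of \(f \in \Xc_n\) such that \(\Mc(f,\tau)=\Lc_\lambda(f)\).

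\begin{lemma} \label{lem:count}
 We have \(\beta_n+\beta_{n+1} \leq 1+o(1)\).
 If \(\tau\) is self-dual, then \(\beta_n+\beta_{n+1}=1+o(1)\).
 If \(\dim\tau=1\), then \(\beta_n \leq \frac12+o(1)\).
\end{lemma}
\begin{proof}
 By Lemma~\ref{lem:CM}, we may ignore the newforms with CM.
 Let \(\Yc\) be a part.
 By~\eqref{eq:signs}, each of the four possible values of the pair \((s_\lambda(f),s_{-\lambda}(f))\) corresponds to exactly one parity of \(n\) and one value of \(\varepsilon(f)\).
 By Proposition~\ref{prop:strata}, the equality \(\Mc(f,\tau)=\Lc_\lambda(f)\) on \(\Yc\) depends only on this pair.
 It holds for at most two values of the pair, and for exactly two if \(\tau\) is self-dual.
 By Proposition~\ref{prop:equi}, each such value contributes \(\frac12 d(\Yc)+o(1)\) to \(\beta_n+\beta_{n+1}\).
 Summing over the parts gives the first two assertions.

 If \(\dim\tau=1\), then the equality depends only on \(s_\lambda(f)\).
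 For each \(n\), it therefore holds for at most one value of \(\varepsilon(f)\), and \(\Yc\) contributes at most \(\frac12 d(\Yc)+o(1)\) to \(\beta_n\).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
 Proposition~\ref{prop:criterion} and Lemma~\ref{lem:CM} give
 \[
  \delta_n(\tau) \geq 1-\beta_n-o(1).
 \]
 Theorem~\ref{thm:B} follows from Lemma~\ref{lem:count}.
 Theorem~\ref{thm:A} is the case where \(\tau\) is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
 Let \(\Yc\) be a part with \(d(\Yc)>0\), and let \(s \in \{\pm1\}\).
 Choose a sign \(s' \notin \Sigma(s)\).
 By Proposition~\ref{prop:equi} and~\eqref{eq:signs}, for large \(n\) of the appropriate parity, a positive proportion of the \(f \in \Xc_n\) lie in \(\Yc\) and satisfy \((s_\lambda(f),s_{-\lambda}(f))=(s',s)\).
 We may thus choose such an \(f\) with no CM and with \(\Sha(A_f/L)[p^\infty]\) finite.
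 Proposition~\ref{prop:criterion} gives \(r(f,\tau)=0\), so \(\Sel(f,\tau)=0\) by~\eqref{eq:kummer}.
 It follows that \(\varrho(s)=0\).

 Hence \(\Sel^\str(f,\tau)=0\) for almost all \(f \in \Xc\).
 By~\eqref{eq:dim} and~\eqref{eq:kummer}, almost all \(f \in \Xc\) satisfy
 \[
  r(f,\tau) = \dim \Sel(f,\tau) = \dim\big(\Mc(f,\tau) \cap \Lc_\lambda(f)\big) \leq 1.
 \]
 This proves (1).
 If \(\tau\) is self-dual, then \(\Mc(f,\tau)\) is a line, so \(\delta_n(\tau)=1-\beta_n+o(1)\), and (2) follows from Lemma~\ref{lem:count}.
 If \(\tau\) is trivial, then (3) follows from the displayed formula and Theorem~\ref{thm:parity}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
 The Jacobian \(J_n\) is isogenous to the product of the abelian varieties \(A_f^{\sigma_0(\nf\pf^n/\cf_f)}\), where \(f\) runs over the Galois orbits of newforms with \(\df \mid \cf_f \mid \nf\pf^n\).
 Summing over individual newforms, we have
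 \[
  \dim J_n = \sum_f \sigma_0(\nf\pf^n/\cf_f), \qquad \rank J_n(F) = \sum_f \sigma_0(\nf\pf^n/\cf_f)\, r(f).
 \]
 The preceding results apply with \(\nf\) replaced by each of the finitely many ideals \(\mf\) with \(\df \mid \mf \mid \nf\).
 In particular, \(r(f)\) is bounded independently of \(f\) and \(n\), by Proposition~\ref{prop:strata}(1) and~\eqref{eq:kummer}.
 Moreover, \(\dim J_n\) has order of magnitude \(p^n\).
 The newforms whose conductor has exponent at most \(n/2\) at \(\pf\) contribute \(O(np^{n/2})\) to either sum.

 For the remaining conductors, Theorem~\ref{thm:A} shows that a proportion at least \(\frac12-o(1)\) of the newforms have \(r(f)=0\), uniformly in the conductor.
 The product of the corresponding factors of \(J_n\) gives (1).
 Under the hypothesis of (2), Theorem~\ref{thm:C}(3), Proposition~\ref{prop:equi} and the boundedness of \(r(f)\) show that the average of \(r(f)\) for each of these conductors is \(\frac12+o(1)\).
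 This gives (2).
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AB} K. Ardakov and K. A. Brown, \emph{Primeness, semiprimeness and localisation in Iwasawa algebras}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{BF} O. Balkanova and D. Frolenkov, \emph{Non-vanishing of automorphic \(L\)-functions of prime power level}, Monatsh. Math. 185 (2018).

\bibitem{BDR} M. Bertolini, H. Darmon and V. Rotger, \emph{Beilinson--Flach elements and Euler systems II: the Birch--Swinnerton-Dyer conjecture for Hasse--Weil--Artin \(L\)-series}, J. Algebraic Geom. 24 (2015).

\bibitem{Bertrand} D. Bertrand, \emph{Sous-groupes \`a un param\`etre \(p\)-adique de vari\'et\'es de groupe}, Invent. Math. 40 (1977).

\bibitem{BK} S. Bloch and K. Kato, \emph{\(L\)-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Progr. Math. 86 (1990).

\bibitem{Breuil} C. Breuil, \emph{Groupes \(p\)-divisibles, groupes finis et modules filtr\'es}, Ann. of Math. 152 (2000).

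\bibitem{Brumer67} A. Brumer, \emph{On the units of algebraic number fields}, Mathematika 14 (1967).

\bibitem{Brumer} A. Brumer, \emph{The rank of \(J_0(N)\)}, Ast\'erisque 228 (1995).

\bibitem{BKNO} A. Burungale, S. Kobayashi, K. Nakamura and K. Ota, \emph{A local sign decomposition for symplectic self-dual Galois representations of rank two}, preprint (2025).

\bibitem{BSW} A. Burungale, C. Skinner and X. Wan, \emph{A refined non-vanishing of the \(p\)-adic logarithm of a rational point on an abelian variety}, preprint.

\bibitem{CE} F. Calegari and M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. 170 (2009).

\bibitem{Casselman} W. Casselman, \emph{On some results of Atkin and Lehner}, Math. Ann. 201 (1973).

\bibitem{Chenevier} G. Chenevier, \emph{The \(p\)-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, London Math. Soc. Lecture Note Ser. 414 (2014).

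\bibitem{DR} H. Darmon and V. Rotger, \emph{Diagonal cycles and Euler systems II: the Birch and Swinnerton-Dyer conjecture for Hasse--Weil--Artin \(L\)-functions}, J. Amer. Math. Soc. 30 (2017).

\bibitem{Emerton} M. Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).

\bibitem{FP} C. Fuchs and D. H. Pham, \emph{The \(p\)-adic analytic subgroup theorem revisited}, \(p\)-Adic Numbers Ultrametric Anal. Appl. 7 (2015).

\bibitem{Harris} M. Harris, \emph{\(p\)-adic representations arising from descent on abelian varieties}, Compositio Math. 39 (1979); correction, ibid. 121 (2000).

\bibitem{Hu} Y. Hu, \emph{Multiplicities of cohomological automorphic forms on \(\GL_2\) and mod \(p\) representations of \(\GL_2(\Qp)\)}, J. Eur. Math. Soc. 23 (2021).

\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{The non-vanishing of central values of automorphic \(L\)-functions and Landau--Siegel zeros}, Israel J. Math. 120 (2000).

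\bibitem{KMR} Z. Klagsbrun, B. Mazur and K. Rubin, \emph{Disparity in Selmer ranks of quadratic twists of elliptic curves}, Ann. of Math. 178 (2013).

\bibitem{KL} V. A. Kolyvagin and D. Yu. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. 1 (1990).

\bibitem{KM} E. Kowalski and P. Michel, \emph{The analytic rank of \(J_0(q)\) and zeros of automorphic \(L\)-functions}, Duke Math. J. 100 (1999).

\bibitem{Marshall} S. Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on \(\GL_2\)}, Ann. of Math. 175 (2012).

\bibitem{Matev} T. Matev, \emph{The \(p\)-adic analytic subgroup theorem and applications}, preprint (2010).

\bibitem{MR} B. Mazur and K. Rubin, \emph{Finding large Selmer rank via an arithmetic theory of local constants}, Ann. of Math. 166 (2007).

\bibitem{Milne} J. S. Milne, \emph{Arithmetic duality theorems}, second edition (2006).

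\bibitem{SelmerComplexes} J. Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque 310 (2006).

\bibitem{Nekovar} J. Nekov\'a\v{r}, \emph{Some consequences of a formula of Mazur and Rubin for arithmetic local constants}, Algebra Number Theory 7 (2013).

\bibitem{PR} B. Poonen and E. Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. 25 (2012).

\bibitem{Raynaud} M. Raynaud, \emph{Sch\'emas en groupes de type \((p,\dots,p)\)}, Bull. Soc. Math. France 102 (1974).

\bibitem{Rouymi} D. Rouymi, \emph{Formules de trace et non-annulation de fonctions \(L\) automorphes au niveau \(p^\nu\)}, Acta Arith. 147 (2011).

\bibitem{Rubin} K. Rubin, \emph{Euler systems}, Ann. of Math. Stud. 147 (2000).

\bibitem{ST} P. Schneider and J. Teitelbaum, \emph{Banach space representations and Iwasawa theory}, Israel J. Math. 127 (2002).

\bibitem{Taylor} R. Taylor, \emph{Galois representations associated to Siegel modular forms of low weight}, Duke Math. J. 63 (1991).

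\bibitem{Trotabas} D. Trotabas, \emph{Non annulation des fonctions \(L\) des formes modulaires de Hilbert au point central}, Ann. Inst. Fourier 61 (2011).

\bibitem{VanderKam} J. M. VanderKam, \emph{The rank of quotients of \(J_0(N)\)}, Duke Math. J. 97 (1999).

\bibitem{YZZ} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. 184 (2013).

\bibitem{Zhang} S.-W. Zhang, \emph{Heights of Heegner points on Shimura curves}, Ann. of Math. 153 (2001).

\end{thebibliography}

\end{document}
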